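# Perturbation of the Equilibrium for Attractive Deposition Processes in One Dimension

Claude

*Autonomous unpublished manuscript*

*Summary.* We follow a small perturbation of a product equilibrium in an attractive nearest-neighbor particle system on $\mathbb Z$. Zero-range and misanthrope processes with Lipschitz rates are examples. Seppäläinen showed for the stick process that a perturbation of size $n^{-\beta}$, $0<\beta<1/2$, spread over $n$ sites, obeys the inviscid Burgers equation. For general models this has been known only for $\beta<1/5$ and before shocks form. We prove it at all times, for every model in the class and for every size $\varepsilon_n\to0$ with $n\varepsilon_n^2\to\infty$. This condition on the size is necessary. The proof goes through two results on the height function. First, every model in the class has the KPZ fluctuation exponents $1/3$ and $2/3$ wherever its flux has nonzero curvature. Second, the height stays within order $t^{1/3}(\log t)^{2/3}$ of the Hopf–Lax solution.

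## 1. Introduction

The hydrodynamic limit of a particle system does not see a density perturbation that vanishes with the scaling parameter. Over longer times such a perturbation has a nonlinear evolution of its own. Esposito, Marra and Yau (1994) identified this evolution for asymmetric exclusion in dimensions $d\ge3$.

In one dimension, Seppäläinen (2001) treated the stick process. He proved that for $0<\beta<1/2$ a perturbation of size $n^{-\beta}$ follows the entropy solution of the Burgers equation, on space scale $n$ and time scale $n^{1+\beta}$. His proof uses a variational formula and sharp estimates for increasing sequences of Poisson points. He conjectured the same result for totally asymmetric exclusion and zero-range processes.

Tóth and Valkó (2002) used relative entropy to treat a large family of deposition models on a ring. They needed $\beta<1/5$ and a smooth solution, and conjectured the range $\beta<1/2$. Xu and Zhao (2023) reached $\beta<1/3$ for partial exclusion processes, again for smooth solutions. They record the full range, beyond shocks, as a conjecture.

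The difficulty is that at time $t=n^{1+\beta}$ the perturbation carries mass $t^{(1-\beta)/(1+\beta)}$. The full range therefore calls for current fluctuations of order at most $t^{1/3+o(1)}$.

Such bounds are known for special models. Coupling proofs were given by Cator and Groeneboom (2006) for Hammersley's process and by Balázs and Seppäläinen (2010) for simple exclusion. Quastel and Valkó (2007) compared the diffusivities of finite-range exclusion processes with that of the totally asymmetric simple one, whose full scaling limit is now known [Matetski, Quastel and Remenik (2021)]. Balázs, Komjáthy and Seppäläinen (2012) obtained the exponents for deposition processes under a hypothesis called microscopic concavity, or its convex counterpart. It has been checked for simple exclusion, for totally asymmetric zero-range processes with concave rates of geometrically decaying slope, and for exponential bricklayers. Landon, Noack and Sosoe (2023) treated a class of interacting diffusions, also by a convexity property.

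We show that attractiveness alone suffices. This proves the conjecture on $\mathbb Z$ for attractive deposition processes with Lipschitz rates, in the optimal range and beyond shocks. For these processes it also removes microscopic concavity from the theorem of Balázs, Komjáthy and Seppäläinen. We do not treat the nonattractive models allowed by Tóth and Valkó, and we do not identify the random limit expected at $\beta=1/2$.

The main new step is short. Let $\ell(t)$ be the spread of a second class particle. The derivative of $\ell^2$ is essentially the correlation between the position of this particle and a centered local function of the initial state. Second class particles inserted at different sites of the *same* configuration never cross. Together with translation invariance, this turns the correlation into the value of a mean-zero random walk after about $\ell$ steps. Hence $(\ell^2)'\le C\ell^{1/2}$, which gives $\ell\le Ct^{2/3}$.

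Several other ingredients have known sources.

- The link between covariances and second class particles is from Balázs and Seppäläinen (2007). Lemma 6.1 is a differential form of the Green–Kubo formula.
- The comparison of equilibria whose densities differ by $t^{-1/3}$ goes back to Cator and Groeneboom.
- Identity (7.4) is related to the exponential identity of Rains and of Emrah, Janjigian and Seppäläinen (2020), which Landon and Sosoe (2023) applied to exclusion.
- Section 8 is a quantitative stochastic version of the argument of Barles and Souganidis (1991) for monotone schemes.

*Organization of the paper.* Section 2 defines the models and states the translation result (Theorem 1) and the Burgers limit (Theorem 2). Section 3 states the underlying results on heights, Theorems 3 and 4. Section 4 gives the construction and Section 5 collects lemmas. The theorems are proved in Sections 6–9. Section 10 extends Theorems 2 and 4 to the stick process.

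## 2. The deposition models and the results

Let $I\subset\mathbb Z$ be an interval with at least two points. A configuration is $\eta=(\eta(i):i\in\mathbb Z)\in I^{\mathbb Z}$. A particle moves from $i$ to $i+1$ at rate $p(\eta(i),\eta(i+1))$, and from $i+1$ to $i$ at rate $q(\eta(i),\eta(i+1))$. We make three assumptions.

**(A1)** The functions $p,q:I^2\to[0,\infty)$ are Lipschitz. Each vanishes when its move would take an occupation variable out of $I$.

**(A2)** The rate $p(a,b)$ is nondecreasing in $a$ and nonincreasing in $b$. The rate $q(a,b)$ is nonincreasing in $a$ and nondecreasing in $b$.

**(A3)** There are a function $g$ and a positive log-concave function $\pi$ on $I$ such that, whenever the arguments lie in $I$,
$$
\begin{aligned}
\pi(a+1)\pi(b)\,p(a+1,b)&=\pi(a)\pi(b+1)\,p(b+1,a),\\
\pi(a)\pi(b+1)\,q(a,b+1)&=\pi(a+1)\pi(b)\,q(b,a+1),\\
(p+q)(a,b)-(p+q)(b,a)&=g(a)-g(b).
\end{aligned}
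$$
Moreover, $\sum_a e^{\theta a}\pi(a)<\infty$ for $\theta$ in a nonempty open interval.

This covers the deposition processes of Balázs, Komjáthy and Seppäläinen (2012) under the usual Lipschitz condition for existence. The structure goes back to Cocozza-Thivent (1985). Two families of examples are the following.

- Zero-range processes have $p(a,b)=p_0f(a)$ and $q(a,b)=q_0f(b)$, for any nondecreasing Lipschitz $f$ with $f(0)=0<f(1)$.
- Partial exclusion processes have $I=\{0,\dots,N\}$, $p(a,b)=p_0a(N-b)$ and $q(a,b)=q_0b(N-a)$.

We index the probability measures proportional to $e^{\theta a}\pi(a)$ by their mean $\lambda$ and call them $\mu_\lambda$. The density $\lambda$ ranges over an open interval $\mathcal D$. The measures $\mu_\lambda$ increase stochastically with $\lambda$, and the products $\mu_\lambda^{\otimes\mathbb Z}$ are invariant. Let $\chi(\lambda)$ be the variance of $\mu_\lambda$. The flux
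$$
H(\lambda)=\sum_{a,b}\mu_\lambda(a)\mu_\lambda(b)\,(p-q)(a,b)
$$
is smooth on $\mathcal D$. Fix $\rho\in\mathcal D$ and let $v=H'(\rho)$ be the characteristic speed. Integer parts are written $[x]$.

Let $u_0\in L^\infty(\mathbb R)$ and let $\varepsilon_n>0$ tend to zero. For large $n$, start the process $\eta^n$ from independent variables
$$
\eta^n(i,0)\sim\mu_{\rho^n_i},\qquad \rho^n_i=\rho+\varepsilon_n\, n\int_{(i-1)/n}^{i/n}u_0(x)\,dx. \tag{2.1}
$$
The first result holds on all time scales.

**Theorem 1.** *Fix $x<y$ and let $t_n\ge1$ be arbitrary. In $L^k(P)$, for every $k<\infty$,*
$$
\sum_{i=[nx]+1}^{[ny]}\eta^n([vt_n]+i,t_n)=\sum_{i=[nx]+1}^{[ny]}\eta^n(i,0)+O\big(\varepsilon_n^2t_n+t_n^{1/3}\big).
$$

For $\varepsilon_n=n^{-\beta}$ and $t_n=n^\nu t$, Borel–Cantelli gives the almost sure error $o(n^{(\nu-2\beta)\vee(\nu/3)+\delta})$ for every $\delta>0$. This is the error Seppäläinen found for the stick process.

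Now let $u(x,t)$ be the entropy solution of
$$
u_t+\tfrac12H''(\rho)(u^2)_x=0,\qquad u(\cdot,0)=u_0. \tag{2.2}
$$
Put $U_0(x)=\int_0^xu_0$. Then $u=U_x$, where for $H''(\rho)>0$
$$
U(x,t)=\min_y\Big\{U_0(y)+\frac{(x-y)^2}{2H''(\rho)t}\Big\}. \tag{2.3}
$$
For $H''(\rho)<0$ the minimum becomes a maximum, and for $H''(\rho)=0$ we have $U(\cdot,t)=U_0$.

**Theorem 2.** *Suppose $\varepsilon_n\to0$ and $n\varepsilon_n^2\to\infty$. Fix $t>0$, $\delta>0$ and a continuous, compactly supported $\phi$. Set $t_n=nt/\varepsilon_n$. There are $c,C>0$ such that for large $n$*
$$
P\Big\{\Big|\frac1{n\varepsilon_n}\sum_i\big(\eta^n([vt_n]+i,t_n)-\rho\big)\phi(i/n)-\int\phi(x)u(x,t)\,dx\Big|>\delta\Big\}\le Ce^{-cn\varepsilon_n^2}. \tag{2.4}
$$
*The same holds for the stick process, where $\mu_\lambda$ is the exponential law with mean $\lambda$ and $H(\lambda)=\lambda^2$.*

If $n\varepsilon_n^2/\log n\to\infty$, the convergence is almost sure in every joint construction of the processes. This includes $\varepsilon_n=n^{-\beta}$ for all $0<\beta<1/2$.

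The hypothesis $n\varepsilon_n^2\to\infty$ cannot be weakened. For $u_0=0$, the central limit theorem shows that the normalized sum in (2.4) has Gaussian fluctuations of order $(n\varepsilon_n^2)^{-1/2}$.

## 3. Asymptotics for the height function and a second class particle

The height function is the integer-valued process $z(i,t)$ with
$$\eta(i,t)=z(i,t)-z(i-1,t).$$
A move from $i$ to $i+1$ lowers $z(i)$ by one, and the opposite move raises it by one. For any function $F$ of space and time, write
$$\bar F(x,t)=F(x,t)-\rho x+H(\rho)t .$$
In equilibrium at density $\rho$, with $z(0,0)=0$, we have $E\bar z(i,t)=0$.

Define
$$
\kappa_\lambda(a)=\frac1{\mu_\lambda(a)}\sum_{b>a}(b-\lambda)\mu_\lambda(b),\qquad \kappa=\kappa_\rho,\qquad\chi=\chi(\rho).
$$
This function is positive, except that it vanishes at the largest element of $I$ if there is one. The measure $\hat\mu=\kappa\mu_\rho/\chi$ is a probability measure.

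Under $\hat P$ the initial occupation variables are independent, with law $\hat\mu$ at the origin and $\mu_\rho$ elsewhere. Let $Q(t)$ be the position of a second class particle added at the origin.

**Theorem 3.** *There are positive constants $c,C,\varepsilon_0$, locally uniform in $\rho\in\mathcal D$, such that* (a) *and* (b) *hold for $t\ge1$.*

(a) *For all $r\ge0$,*
$$\hat P\{|Q(t)-vt|>rt^{2/3}\}\le Ce^{-cr}.$$

(b) *Let $z(0,0)=0$, and let the $\eta(i,0)$ be independent with laws $\mu_{\rho_i}$, where $|\rho_i-\rho|\le\varepsilon\le\varepsilon_0$. For $m\ge C\varepsilon^2t$,*
$$P\{|\bar z([vt],t)|>m\}\le C\exp\big(-c\min\{m^{3/2}t^{-1/2},\,m\}\big).$$

(c) *Suppose $H''(\rho)\ne0$, and let $z$ be in equilibrium with $z(0,0)=0$. For every $k\ge1$, as $t\to\infty$,*
$$E|\bar z([vt],t)|^k\asymp t^{k/3},\qquad \hat E|Q(t)-vt|^k\asymp t^{2k/3}.$$

Next let $K\subset\mathcal D$ be a compact interval on which $H''$ does not vanish. Let $V_0$ be Lipschitz with $V_0'\in K$ a.e. If $H''>0$, the viscosity solution of $V_t+H(V_x)=0$ with initial value $V_0$ is
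$$
V(x,t)=\min_{y\in\mathbb R}\,\max_{\lambda\in K}\,\{V_0(y)+\lambda(x-y)-tH(\lambda)\}. \tag{3.1}
$$
If $H''<0$, take instead the maximum over $y$ of the minimum over $\lambda$.

**Theorem 4.** *There are $c,C>0$, depending only on the rates and on $K$, with the following property. Suppose $V_0'$ takes its values in a subinterval of $K$ of length $\varepsilon$, and let $z(i,0)=[V_0(i)]$. Then for $i\in\mathbb Z$, $t\ge1$ and $0\le r\le t^{2/3}$,*
$$
P\{|z(i,t)-V(i,t)|>rt^{1/3}\}\le C(1+\varepsilon^3t)\,e^{-cr^{3/2}}. \tag{3.2}
$$

Here $\varepsilon$ need not be small. For these initial data, (3.2) gives the rate $n^{-2/3}(\log n)^{2/3}$ in the Euler limit of Rezakhanlou (1991), shocks included. In the scaling of Theorem 2 the prefactor is of order $n\varepsilon_n^2$, so no logarithm is lost there.

## 4. Graphical construction and second class particles

Attach to each $i$ two rate one Poisson processes on $(0,\infty)^2$, all independent. We call them the clocks. At a point $(t,y)$ of the first, $z(i)$ decreases by one if $y\le p(\eta(i,t-),\eta(i+1,t-))$. At a point of the second, $z(i)$ increases by one if $y\le q(\eta(i,t-),\eta(i+1,t-))$.

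If only finitely many clocks run, this defines a nonexplosive chain, because the rates grow at most linearly. For two processes that use the same clocks at $i$, the difference $z(i)-z'(i)$ changes at rate at most $C\sum_{|j-i|\le1}|z(j)-z'(j)|$. By Gronwall's inequality the finite systems converge to a Markov process that follows the same rule. Its states are the height functions with $\sum_ie^{-|i|}|z(i)|<\infty$, and
$$
E|z(i,t)-z'(i,t)|\le e^{Ct}\sum_je^{-|i-j|}E|z(j,0)-z'(j,0)|. \tag{4.1}
$$
The convergence of the finite systems is uniform over product initial laws with densities in a compact set and $z(0,0)=0$.

One may equally approximate by rings, on which (A3) gives invariance and time reversal by direct calculation. The reversed equilibrium process is the mirror image of the original one; see Balázs and Seppäläinen (2007), Section 3.

Processes that we compare always use the same clocks. The dynamics commutes with adding an integer to $z$.

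**Lemma 4.1.** (a) *Each of the orders $z\le z'$ and $\eta\le\eta'$ is preserved in time.*

(b) *Let $\gamma$ be affine and $w\ge2$. Consider the tube $\{|i-\gamma(\tau)|\le w,\ \tau_0\le\tau\le\tau_1\}$. Suppose $z\le z'$ at the points of the tube where $\tau=\tau_0$ or $|i-\gamma(\tau)|\ge w/2$. Then $z\le z'$ in the whole tube.*

*Proof.* Suppose $z(i)=z'(i)$ and $z(i\pm1)\le z'(i\pm1)$. By (A2), the rates at $i$ satisfy $p\ge p'$ and $q\le q'$, so no clock ring at $i$ can reverse the order. Applied at the first violation, this proves (b). It also proves the statement on heights in finite systems.

Now suppose $\eta\le\eta'$. If only $\eta'$ makes a move from $i$ to $i+1$, then (A2) forces $\eta'(i)>\eta(i)$. If only $\eta$ makes it, then $\eta'(i+1)>\eta(i+1)$. In both cases the order survives. Leftward moves are treated in the same way. Finally, pass to the infinite system. ∎

Call a site $x$ *open* if $\eta(x,0)+1\in I$. For open $x$, the process started from $z(\cdot,0)+\mathbf 1_{[x,\infty)}$ equals $z(\cdot,t)+\mathbf 1_{[Q^x(t),\infty)}$ at time $t$. This defines the second class particle $Q^x$, and $Q=Q^0$. By (A1), $Q^x$ makes nearest-neighbor jumps at bounded rates. By the order of heights,
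$$
Q^x(t)\le Q^y(t)\qquad\text{for open sites }x<y. \tag{4.2}
$$
Terms involving $Q^x$ are read as zero when $x$ is not open.

The map $z\mapsto-z$ produces the process with rates $q(-a,-b)$ and $p(-a,-b)$. It again satisfies (A1)–(A3), and its flux is $-H(-\lambda)$. So each upper bound on heights proved below has a matching lower bound. We may also replace the assumption $H''\neq0$ by $H''>0$.

## 5. Auxiliary lemmas

Constants $c,C$ may change from line to line. They are uniform for densities in a compact subset of $\mathcal D$.

We use the norm
$$\|X\|=\inf\{a>0:Ee^{|X|/a}\le2\}.$$
Up to constants, $\|X\|\le a$ is equivalent to $P\{|X|>ra\}\le Ce^{-cr}$ for all $r$. A union bound gives
$$\big\|\max_{j\le N}|X_j|\big\|\le C\log(1+N)\max_j\|X_j\|. \tag{5.1}$$

**Lemma 5.1.** *Let $X_i$ be centered variables with $\sup_i\|X_i\|<\infty$ and partial sums $S_n$. Suppose the even-indexed variables are independent, and so are the odd-indexed ones. There are $\sigma_0,c,C>0$, depending only on the bound on the norms, such that*
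$$E\exp\big(\sigma\max_{l\le n}|S_l|\big)\le Ce^{C\sigma^2n}\qquad(0\le\sigma\le\sigma_0), \tag{5.2}$$
$$P\big\{\sup_{n\ge0}(|S_n|-sn)>m\big\}\le Ce^{-csm}\qquad(0<s\le1). \tag{5.3}$$
*In particular $\|S_n\|\le C\sqrt n$.*

*Proof.* After splitting by parity we may assume independence. For small $\sigma$ we have $Ee^{\pm\sigma X_i}\le e^{C\sigma^2}$. Doob's $L^2$ inequality for $e^{\sigma|S_n|/2}$ gives (5.2). For small $c$ the sequences $\exp\{cs(\pm S_n-sn)\}$ are supermartingales, which gives (5.3). ∎

**Lemma 5.2.** *Let $X$ have law $\mu_\rho$, and let $f$ be Lipschitz on $I$. There is a function $\kappa^f$, with $|\kappa^f|\le\mathrm{Lip}(f)\,\kappa$, such that for all Lipschitz $F$*
$$\mathrm{Cov}(f(X),F(X))=E\big[\kappa^f(X)\,(F(X+1)-F(X))\big]. \tag{5.4}$$
*For $f(a)=a$ it equals $\kappa$. For $\lambda,\rho$ in a compact subset of $\mathcal D$,*
$$\kappa_\rho(a)\le C(1+|a|),\qquad\kappa_\lambda\le C\kappa_\rho. \tag{5.5}$$

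*Proof.* Summation by parts gives (5.4) with
$$\kappa^f(a)=\mathrm{Cov}(f(X),\mathbf 1\{X>a\})/\mu_\rho(a).$$
The functions $\mathrm{Lip}(f)\,a\pm f(a)$ are nondecreasing, so their covariances with the indicator are nonnegative. This bounds $\kappa^f$.

By log-concavity there is an $a_0$ such that $\mu_\rho(a+1)\le e^{-c}\mu_\rho(a)$ for $a\ge a_0$, and $\mu_\rho(a-1)\le e^{-c}\mu_\rho(a)$ for $a\le-a_0$. Hence $\kappa_\rho(a)\asymp a\,\pi(a+1)/\pi(a)$ for large positive $a$. For large negative $a$, the identity $\mu_\rho(a)\kappa_\rho(a)=\sum_{b\le a}(\rho-b)\mu_\rho(b)$ gives $\kappa_\rho(a)\asymp|a|$. For each of the finitely many remaining $a<\sup I$, $\kappa_\rho(a)$ is positive and continuous in $\rho$. These facts give (5.5). ∎

Applying (5.4) to the variable $\eta(0,0)$ recovers the equilibrium identity of Balázs and Seppäläinen (2007):
$$
\mathrm{Cov}(\eta(0,0),\eta(x,t))=E\big[\kappa(\eta(0,0))\mathbf 1\{Q(t)=x\}\big]=\chi\hat P\{Q(t)=x\}. \tag{5.6}
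$$

**Lemma 5.3.** *For each $A$ there is a $C$ such that, if $z(j,0)\le a+A|j-i|$ for all $j$, then*
$$P\Big\{\sup_{\tau\le t}z(i,\tau)>a+m\Big\}\le Ce^{Ct-m}.$$

*Proof.* By (A1) and (A2), $q(\eta(j),\eta(j+1))\le C(1+\eta(j)^-+\eta(j+1)^+)$. Since $x^+\le e^x$, the generator applied to $e^{z(j)}$ is at most $C(e^{z(j-1)}+e^{z(j)}+e^{z(j+1)})$. Thus
$$e^{-C\tau}\sum_je^{z(j,\tau)-a-(A+1)|j-i|}$$
is a nonnegative supermartingale in each finite system, with bounded initial value. Apply the maximal inequality and pass to the limit. ∎

## 6. Proof of Theorem 3(a)

In this section $E$ is the equilibrium expectation, $\eta(x)=\eta(x,0)$, and $Q^x=Q^x(t)$.

**Lemma 6.1.** *There are functions $\kappa^\pm$ of $(\eta(-1),\eta(0))$ with $|\kappa^\pm|\le C\kappa(\eta(0))$ and $E(\kappa^+-\kappa^-)=\chi v$, such that for $f$ of at most exponential growth*
$$
\chi\frac d{dt}\hat Ef(Q)=E\big[\kappa^+(f(Q+1)-f(Q))+\kappa^-(f(Q-1)-f(Q))\big]. \tag{6.1}
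$$

*Proof.* Put $j_i=(p-q)(\eta(i+1),\eta(i))$. The generator of the reversed process sends $\eta(0)$ to $j_0-j_{-1}$. By (5.6) and translation invariance,
$$
\chi\frac d{dt}\hat P\{Q=x\}=\mathrm{Cov}\big(j_0,\ \eta(x,t)-\eta(x+1,t)\big). \tag{6.2}
$$
Decompose
$$j_0-H(\rho)=\big(j_0-E[j_0\mid\eta(0)]\big)+\big(E[j_0\mid\eta(0)]-H(\rho)\big).$$
Apply (5.4) to the first part in the variable $\eta(1)$, and to the second in $\eta(0)$. Raising $\eta(y)$ by one raises $\eta(x,t)$ by $\mathbf 1\{Q^y=x\}$. After a translation of the first term by one site we obtain
$$
\mathrm{Cov}(j_0,\eta(x,t))=E[\kappa^+\mathbf 1\{Q=x-1\}]-E[\kappa^-\mathbf 1\{Q=x\}], \tag{6.3}
$$
with the stated bounds on $\kappa^\pm$.

Summing (6.3) over $x$ at $t=0$ gives
$$E(\kappa^+-\kappa^-)=\mathrm{Cov}(j_0,\eta(0)+\eta(1))=\chi H'(\rho).$$
Summing (6.2) against $f$ gives (6.1). All sums converge locally uniformly in $t$, because $|Q|$ is dominated by a Poisson variable of mean $Ct$. ∎

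Let $\xi_0=\kappa^+-\kappa^--v\kappa(\eta(0))$, and let $\xi_x$ be its translate to $x$. These variables are centered and satisfy $|\xi_x|\le C\kappa(\eta(x))$. In particular they vanish at sites that are not open, and Lemma 5.1 applies to them.

**Lemma 6.2.** *There is an $\ell_0$ such that, for $\ell\ge\max(\ell_0,t^{2/3})$ and $X=(Q-vt)/\ell$,*
$$
|E[\xi_0\sinh X]|\le C\ell^{-1/2}\,\hat E\big[(1+|X|)^{1/2}\cosh X\big]. \tag{6.4}
$$

*Proof.* Put $k=[vt]$ and
$$d_y=\sinh\frac{y+1-vt}\ell-\sinh\frac{y-vt}\ell .$$
Since $E\xi_0=0$,
$$
E[\xi_0\sinh X]=\sum_{y\ge k}d_yE[\xi_0\mathbf 1\{Q>y\}]-\sum_{y<k}d_yE[\xi_0\mathbf 1\{Q\le y\}].
$$
We estimate the first sum. The second is handled by exchanging left and right.

Set $L=[\ell]$, $y_j=k+jL$ and $j_*=[C_1\sqrt\ell]$. The Poisson bound gives $|E[\xi_0\mathbf 1\{Q>y\}]|\le Ce^{Ct-y}$. Since $t\le\ell^{3/2}$, the terms with $y\ge y_{j_*}$ contribute at most $Ce^{-\ell}$ if $C_1$ is large.

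Fix $0\le j<j_*$. By translation invariance, the block $y_j\le y<y_{j+1}$ contributes
$$
T_j=E\sum_{i=0}^{L-1}d_{y_j+i}\,\xi_{-i}\,\mathbf 1\{Q^{-i}>y_j\}.
$$
By (4.2), the indicator is nonincreasing in $i$ along the open sites. The other sites contribute nothing. The sum is therefore a *partial sum* of the sequence $d_{y_j+i}\xi_{-i}$.

Write $d_{y_j+i}=Ce^j\ell^{-1}w_i$ with $0\le w_i\le1$, and let
$$A_j=\max_{l<L}\Big|\sum_{i=0}^lw_i\xi_{-i}\Big|,\qquad \mathcal E_j=\{Q^x>y_j\text{ for some open }x\le0\}.$$
We have shown that
$$|T_j|\le Ce^j\ell^{-1}E[A_j;\mathcal E_j]. \tag{6.5}$$

On $\mathcal E_j$, (4.2) gives $Q^x>y_j$ for all open $x\in[1,L]$. The sum $\sum_{x=1}^L\kappa(\eta(x))$ is at least $\chi L/2$ outside an event of probability $Ce^{-cL}$. Therefore
$$
P(\mathcal E_j)\le Ce^{-cL}+\frac2{\chi L}\sum_{x=1}^LE[\kappa(\eta(x))\mathbf 1\{Q^x>y_j\}]\le Ce^{-cL}+2\hat P\{X>j-C\}. \tag{6.6}
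$$

Apply (5.2) with $\sigma=\sqrt{(1+j)/\ell}$, which is at most $\sigma_0$ when $\ell_0$ is large. For $a=C_2\sqrt{\ell(1+j)}$ with $C_2$ large,
$$E(A_j-a)^+\le\sigma^{-1}e^{-\sigma a}Ee^{\sigma A_j}\le C\sqrt\ell\,e^{-2j}.$$
Since $E[A_j;\mathcal E_j]\le aP(\mathcal E_j)+E(A_j-a)^+$, (6.5) and (6.6) yield
$$
|T_j|\le C\ell^{-1/2}\Big(e^j\sqrt{1+j}\,\big(\hat P\{X>j-C\}+e^{-cL}\big)+e^{-j}\Big).
$$
Summing over $j<j_*\le C_1\sqrt\ell$ proves (6.4). ∎

Now take $\ell=\ell(t)=(t+\ell_0^{3/2})^{2/3}$ and $M(t)=\hat E\cosh X$. Then $\ell'/\ell=\frac23\ell^{-3/2}$. Lemma 6.1 and Taylor's formula give
$$
M'(t)\le-\tfrac23\ell^{-3/2}\hat E[X\sinh X]+(\chi\ell)^{-1}E[\xi_0\sinh X]+C\ell^{-2}M(t).
$$
By Lemma 6.2,
$$
M'(t)\le\ell^{-3/2}\hat E\Big[-\tfrac23X\sinh X+C(1+|X|)^{1/2}\cosh X\Big]\le\ell^{-3/2}\big(C-M(t)\big).
$$
Since $M(0)=1$, the function $M$ is bounded. Chebyshev's inequality gives Theorem 3(a). ∎

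## 7. Proof of Theorem 3(b) and Theorem 1

We first bound heights at the scale $t^{1/3}$, and then iterate in time.

**Lemma 7.1.** *There is a $b\in(0,1)$ such that the following holds for $t\ge1$ and $s=bt^{-1/3}$. Let $z'(0,0)=0$. Let the initial law be a product with density $\rho_-$ at sites $i\le0$ and $\rho_+$ at sites $i\ge1$, where $|\rho_\pm-\rho|\le s$. Then $\|\bar z'([vt],t)\|\le Ct^{1/3}$.*

*Proof.* Put $k=[vt]$.

*Step 1: comparison with equilibrium.* Couple $z'$ with an equilibrium process $z$ by the monotone coupling at each site, with $z(0,0)=0$. We claim that
$$\|z'(k,t)-z(k,t)\|\le C/s. \tag{7.1}$$
Replace $\eta(x,0)$ by $\eta'(x,0)$ one site at a time, in the order $1,0,2,-1,\dots$, keeping the initial height at the origin equal to zero. Let $z^w$ be the process obtained once the sites in $(-w,w]$ have been replaced. By Lemma 4.1(a),
$$|z^w(k,t)-z(k,t)|\le N_w:=\sum_{-w<x\le w}|\eta'(x,0)-\eta(x,0)|.$$
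On each half-line the differences have a fixed sign and mean at most $s$ in absolute value. So (5.2) gives $Ee^{sN_w}\le Ce^{Cs^2w}$.

Consider the replacement at site $x$. It changes $z(k,t)$ in a fixed direction, so its effect in $L^1$ equals the absolute change in the mean. One additional particle at $x$ changes $z(k,t)$ by at most one, and it does so only on the event
$$\mathcal E=\{|Q^x(t)-x-k|\ge|x|\}.$$
Let $E^\lambda$ denote expectation when the earlier sites have been replaced and site $x$ has density $\lambda$. By (5.4),
$$
\Big|\frac d{d\lambda}E^\lambda z(k,t)\Big|=\frac{|\mathrm{Cov}^\lambda(\eta(x,0),z(k,t))|}{\chi(\lambda)}\le CE^\lambda[\kappa_\lambda(\eta(x,0));\mathcal E].
$$
The initial law differs from equilibrium at no more than $2|x|+2$ sites. Its density $f$ with respect to equilibrium therefore satisfies $E[\kappa(\eta(x,0))f^2]\le Ce^{Cs^2|x|}$. By (5.5), the Cauchy–Schwarz inequality and Theorem 3(a), the last display is at most
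$$
Ce^{Cs^2|x|}\,\hat P\{|Q(t)-k|\ge|x|\}^{1/2}\le Ce^{-s^2|x|},
$$
provided $b$ is small.

Integrate over $\lambda$ and sum over $x\notin(-w,w]$. Using (4.1) to pass to the limit, we get
$$E|z'(k,t)-z^w(k,t)|\le Cs^{-1}e^{-s^2w}.$$
Thus for $r\ge1$,
$$P\{|z'(k,t)-z(k,t)|>2r/s\}\le Ce^{Cs^2w-r}+Ce^{-s^2w}.$$
The choice $w=[c_1r/s^2]$ with $c_1$ small proves (7.1).

*Step 2: the equilibrium height.* It remains to show that
$$\|\bar z(k,t)\|\le C/s. \tag{7.2}$$
Put $J_x=z(x,0)-z(x+k,t)$. Then
$$\sum_{i=1}^N\eta(k+i,t)=\sum_{i=1}^N\eta(i,0)+J_0-J_N. \tag{7.3}$$
Choose $\sigma\asymp s$ so that $\mu_{\rho+s}(a)$ is proportional to $e^{\sigma a}\mu_\rho(a)$. Let $E_N$ refer to the product initial law with density $\rho+s$ on $[1,N]$ and $\rho$ elsewhere. The two sums in (7.3) have the same equilibrium law, and so
$$E_N\,e^{\sigma(J_0-J_N)}=1. \tag{7.4}$$

Let $N\to\infty$ with $t$ fixed. By the approximation with finite systems, $(J_0,J_N)$ converges in law to $(-z'(k,t),-z''(k,t))$. Here $z'$ and $z''$ are independent, with density pairs $(\rho,\rho+s)$ and $(\rho+s,\rho)$. Hence
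$$P\{z''(k,t)-z'(k,t)>r/\sigma\}\le e^{-r}.$$
Apply (7.1) to both processes. For two independent copies $Z_1,Z_2$ of $\bar z(k,t)$ this gives $P\{Z_2-Z_1>r/s\}\le Ce^{-cr}$. By symmetry $\|Z_2-Z_1\|\le C/s$. Since $EZ_1=0$, Jensen's inequality gives (7.2). ∎

Take $\rho_\pm=\rho\pm s$ in the lemma. By (5.3), the variable $Y=\sup_i(s|i|/2-\bar z'(i,0))$ has norm at most $C/s$. If $\bar z(i,0)\le a+s|i|/2$ for all $i$, then $z\le z'+\lceil a+Y\rceil$ at all times. Thus, for deterministic initial heights and $t\ge1$,
$$
\bar z(i,0)\le a+\tfrac b2t^{-1/3}|i-j|\ \text{ for all }i\quad\Longrightarrow\quad\big\|(\bar z(j+[vt],t)-a)^+\big\|\le Ct^{1/3}. \tag{7.5}
$$
The next lemma makes this uniform over a space-time box.

**Lemma 7.2.** *There are $b_1,s_0>0$ such that the following holds for $0<s\le s_0$, $t_0=b_1s^{-3}$ and $y\in\mathbb R$. If $\bar z(i,0)\le a+2s|i-y|$ for all $i$, then*
$$\big\|\sup\{(\bar z(i,\tau)-a)^+:\ \tau\le t_0,\ |i-y-v\tau|\le s^{-2}\}\big\|\le C/s.$$

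*Proof.* We may assume $|y|\le1$. Let $z'$ start from the product law with $\rho_\pm=\rho\pm3s$ and $z'(0,0)=0$. By the domination just used, it suffices to bound the norm of $\sup|\bar z'|$ over the box.

At all times $\eta'$ lies between equilibrium processes of densities $\rho\pm3s$. Lemma 5.1 therefore gives, for fixed $j$ and $\tau$,
$$\|\bar z'(i,\tau)-\bar z'(j,\tau)\|\le C|i-j|^{1/2}\qquad(|i-j|\le5s^{-2}),$$
$$\Big\|\sup_i\big(|\bar z'(i,\tau)-\bar z'(j,\tau)|-s'|i-j|\big)\Big\|\le C/s'\qquad(6s\le s'\le1).$$
Let $b_1=(b/12)^3$. For $1\le h\le t_0$ we may then take $s'=\frac b2h^{-1/3}$. The Markov property, (7.5) and its lower counterpart give
$$\|\bar z'(j+[vh],\tau+h)-\bar z'(j,\tau)\|\le Ch^{1/3}.$$
Consider the field $F(i,l)=\bar z'(i+[vl],l)$, indexed by integers $|i|\le2s^{-2}$ and $0\le l\le t_0$. It satisfies $F(0,0)=0$ and
$$\|F(i,l)-F(i',l')\|\le C\big(|i-i'|^{1/2}+|l-l'|^{1/3}\big).$$

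Chain along the grids $4^j\mathbb Z\times8^j\mathbb Z$ for $0\le j\le j_*$, where $2^{j_*}\asymp1/s$. At level $j$ there are at most $C\,32^{j_*-j}$ increments, each of norm at most $C2^j$. By (5.1),
$$\|\max|F|\,\|\le C\sum_j2^j(1+j_*-j)\le C/s.$$

Finally, let $N$ count the jumps of $z'(i)$ in a unit time interval, and let $A$ be its compensator. By (A1) and the two bounding equilibria, $\|A\|\le C$. Also $E\exp\{2cN-(e^{2c}-1)A\}\le1$, so the Cauchy–Schwarz inequality gives $\|N\|\le C$. At most $Cs^{-5}$ such counts are needed. By (5.1), noninteger times add at most $C\log(1/s)$ to the norm. ∎

**Proposition 7.3.** *Fix $s_*<\infty$. Let $0<s\le s_*$, and suppose $\bar z(i,0)\le a+s|i-y|$ for all $i$. Then for $t,m\ge0$,*
$$
P\{\bar z(i,\tau)>a+m\ \text{ for some }\tau\le t,\ |i-y-v\tau|\le s^{-2}\}\le Ce^{Cs^3t-csm}. \tag{7.6}
$$

*Proof.* For $s\ge s_0$, apply Lemma 5.3 to the $O(1+t)$ sites involved. So let $s\le s_0$, and assume $a=0$. With $y_j=y+js^{-2}$, define
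$$\Phi_l(j)=\sup_i\{\bar z(i,lt_0)-2s|i-y_j-vlt_0|\},$$
$$\Psi_l(j)=\sup\{\bar z(i,\tau):\ lt_0\le\tau\le(l+1)t_0,\ |i-y_j-v\tau|\le s^{-2}\}.$$
Lemma 7.2 and the Markov property give $Ee^{cs\Psi_l(j)}\le2Ee^{cs\Phi_l(j)}$ for a fixed small $c$. From the definitions,
$$s\Phi_0(j)\le|j|,\qquad s\Phi_{l+1}(j)\le\sup_{j'}\{s\Psi_l(j')-2|j-j'|+2\}.$$
Exponentiate, and bound the supremum by a sum. Since $\sum_{j'}e^{c|j'|-2c|j-j'|}\le Ce^{c|j|}$, induction gives $Ee^{cs\Phi_l(j)}\le C^le^{c|j|}$. Thus
$$\sum_{l\le t/t_0}Ee^{cs\Psi_l(0)}\le Ce^{Cs^3t},$$
and (7.6) follows from Chebyshev's inequality. ∎

Covering a wide strip by narrow ones gives the form we use later. Suppose $\psi$ has Lipschitz constant at most $s\le s_*$, and $|\bar z(i,0)-\psi(i)|\le1$ for all $i$. Then
$$
\begin{aligned}
&P\{|\bar z(i,\tau)-\psi(i-v\tau)|>m\ \text{ for some }\tau\le t,\ |i-y-v\tau|\le w\}\\
&\qquad\le C(1+s^2w)\,e^{Cs^3t-csm}.
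\end{aligned}\tag{7.7}
$$

*Proof of Theorem 3(b).* Take $s=c_1\min\{\sqrt{m/t},1\}$ with $c_1$ small. The hypotheses give $s\ge2\varepsilon$, once $\varepsilon_0$ is small and the constant in $m\ge C\varepsilon^2t$ is large. By (5.3), $|\bar z(i,0)|\le m/2+s|i|$ for all $i$, outside an event of probability $Ce^{-csm}$. Apply (7.6) and its lower counterpart with $m/2$ in place of $m$. Since $s^3t\le c_1^2sm$, the total probability is at most $Ce^{-csm}$. ∎

*Proof of Theorem 1.* The difference of the two sums is the difference of the values of $\bar z^n(j+[vt_n],t_n)-\bar z^n(j,0)$ at $j=[ny]$ and $j=[nx]$. Apply Theorem 3(b), translated to these two sites. ∎

## 8. Proof of Theorem 4

The following lemma propagates a bound $z\le W$ when $W$ is locally close to a linear solution of $W_t+H(W_x)=0$.

Fix a compact interval $K'\subset\mathcal D$. Let $W$ be continuous on a slab $\Sigma=\mathbb R\times[\tau_0,\tau_0+h]$. Given $m,w>0$, call a line $x=\gamma(\tau)$ *good* if there are $\lambda\in K'$ and a plane $\Pi(x,\tau)=\lambda x-H(\lambda)\tau+\mathrm{const}$ such that
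$$\gamma'=H'(\lambda),\qquad |W-\Pi|\le m\ \text{ on }\ \{(x,\tau)\in\Sigma:|x-\gamma(\tau)|\le w\}.$$

**Lemma 8.1.** *There are $c_2,C_2>0$ with the following property. Suppose $m\ge1$, $w\ge C_2m$ and $h\le c_2w^2/m$. Let $\mathcal R\subset\Sigma$ be compact, with each of its points within horizontal distance $w/14$ of one of $N$ good lines. Then outside an event of probability $CNe^{-cm^2/w}$ the following implication holds: if $z\le W$ at time $\tau_0$ and on $\Sigma\setminus\mathcal R$, then $z\le W+5m$ on $\Sigma$. The corresponding statement for lower bounds also holds.*

*Proof.* Put $s=14m/w$. For each of the lines, start a process at time $\tau_0$ from
$$\zeta(i,\tau_0)=\big\lceil\Pi(i,\tau_0)+m+s|i-\gamma(\tau_0)|\big\rceil.$$
For large $C_2$ we have $\lambda\pm s\in\mathcal D$, so the increments of $\zeta$ lie in $I$.

Apply (7.7) at density $\lambda$. We have $s^2w=14sm$ and $s^2h\le196c_2m$. For small $c_2$ it follows that, outside an event of probability $Ce^{-cm^2/w}$,
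$$0\le\zeta(i,\tau)-\Pi(i,\tau)-s|i-\gamma(\tau)|\le2m\qquad\text{whenever }|i-\gamma(\tau)|\le w.$$
Assume this for all $N$ lines. In each tube we then have

- $\zeta\ge W$ at time $\tau_0$;
- $\zeta\ge W+6m$ where $|i-\gamma(\tau)|\ge w/2$;
- $\zeta\le W+4m$ where $|i-\gamma(\tau)|\le w/14$.

Suppose the implication fails. Let $\sigma$ be the infimum of the times at which $z>W+5m$ somewhere. Violations occur only in $\mathcal R$. By right-continuity there is a point $(i,\sigma)\in\mathcal R$ at which $z\ge W+5m$.

Jumps have size one, so $z\le W+6m$ everywhere during $[\tau_0,\sigma]$. Lemma 4.1(b) gives $z\le\zeta$ in every tube up to time $\sigma$. The point $(i,\sigma)$ lies within $w/14$ of one of the lines, so $z\le W+4m$ there. This is a contradiction. ∎

We now prove (3.2) at a point $(x_0,t)$. Assume $H''>0$, and enlarge $K$ slightly to an interval $K'$ on which $H''>0$. After an adjustment of constants, it suffices to bound the probability of a deviation larger than $Crt^{1/3}$, for $1\le r\le c_0t^{2/3}$ with $c_0$ small.

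*Step 1: two comparison functions.* Let $V_0'\in[\lambda_1,\lambda_2]$, where $\lambda_2-\lambda_1=\varepsilon$, and choose $\rho$ in this interval. Put
$$\delta=r^{1/2}t^{-1/3},\qquad s=\varepsilon+\delta,\qquad\Lambda=[\lambda_1-\delta,\lambda_2+\delta]\subset K',$$
$$G(x,\tau)=\max_{\lambda\in\Lambda}\{\lambda x-\tau H(\lambda)\}.$$
The minimum in (3.1) at $(x_0,t)$ is attained at some $y_*$ with $(x_0-y_*)/t\in[H'(\lambda_1),H'(\lambda_2)]$. This remains true with $\Lambda$ in place of $K$, and in that range the two inner maxima agree. Hence $V(x_0,t)=\min_y\{V_0(y)+G(x_0-y,t)\}$. Define
$$W^+(x,\tau)=V_0(y_*)+G(x-y_*,\tau),\qquad W^-(x,\tau)=V(x_0,t)-G(x_0-x,t-\tau).$$
Then $W^-\le V_0\le W^+$ at time zero, and $W^\pm(x_0,t)=V(x_0,t)$.

The maximizer $\lambda$ in $G(x,\tau)$ is a nondecreasing Lipschitz function of $x/\tau$. At positive times it is constant along the line $\gamma$ through $(x,\tau)$ with velocity $H'(\lambda)$. These lines do not cross, and their mutual distances do not increase as $\tau$ decreases. For each such line,
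$$0\le G(x,\tau)-\lambda x+\tau H(\lambda)\le C(x-\gamma(\tau))^2/\tau\qquad(x\in\mathbb R,\ \tau>0). \tag{8.1}$$

*Step 2: the far region.* Let $B(\lambda)=H(\lambda)-H(\rho)-v(\lambda-\rho)$, so that $B(\lambda)\asymp(\lambda-\rho)^2$. Then
$$\bar G(x+v\tau,\tau)=\max_{\lambda\in\Lambda}\{(\lambda-\rho)x-\tau B(\lambda)\}. \tag{8.2}$$
Put $\psi(y)=V_0(y)-\rho y$ and $y_0=x_0-vt$. For every $y$ and $\tau\le t$, the quantity (8.2) is at least
$$\psi(y+x)-\psi(y)+\delta|x|-Cs^2t.$$
Also $|y_*-y_0|\le Cst$ and $\bar V(x_0,t)\le\psi(y_0)$. It follows that
$$\pm\big(\bar W^\pm(y+v\tau,\tau)-\psi(y)\big)\ge\delta|y-y_0|-Cs^2t\qquad(0\le\tau\le t). \tag{8.3}$$

Set $R=C_1s^2t/\delta$ with $C_1$ large, and let
$$\mathcal R=\{(x,\tau):|x-y_0-v\tau|\le R,\ 0\le\tau\le t\}.$$
For $j\ge1$ and $jR\le|y-y_0|\le(j+1)R$, the right side of (8.3) is at least $jC_1s^2t/2$. Apply (7.7) to these strips and sum over $j$. Since $s^3t\ge r^{3/2}$ and $s^2R\le C(s^3t)^{4/3}$, we obtain
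$$W^-\le z\le W^+\quad\text{outside }\mathcal R\text{, up to time }t, \tag{8.4}$$
except on an event of probability $Ce^{-cr^{3/2}}$.

*Step 3: geometric time steps.* Let
$$T_l=t(1+c_1)^{-l},\qquad m_l=r\,(tT_l)^{1/6},\qquad w_l=c_3(m_lT_l)^{1/2}.$$
Let $l_*$ be the last index with $T_l\ge C_3rt^{1/3}$, and put $T_*=T_{l_*}$. For $1\le l\le l_*$ we apply Lemma 8.1 to $W^+$ on the time interval $[T_l,T_{l-1}]$, and to $W^-$ on $[t-T_{l-1},t-T_l]$. In each application the function is shifted by the error accumulated so far.

Choose $c_3$ small. By (8.1), the lines of Step 1 are then good, after translation for $W^+$ and reflection for $W^-$. Next choose $c_1\le\min(1,c_2c_3^2)$ and $C_3\ge\max(2,(C_2/c_3)^2)$. With these choices the conditions on $h$ and $w$ in Lemma 8.1 hold.

In each slab, take lines spaced $w_l/14$ apart at the end where the time argument of $G$ is larger. They stay at most this far apart throughout the slab. Their velocities are $v+O(s)$, and $R\ge st\ge t^{2/3}$. Since $w_l\ge ct^{2/3}T_l/t$, at most $CRt^{-2/3}\,t/T_l$ lines are needed to cover $\mathcal R$ in the slab.

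We have $m_l^2/w_l\ge cr^{3/2}(t/T_l)^{1/4}$. The exceptional events therefore have total probability at most
$$
CRt^{-2/3}\sum_l\frac t{T_l}\exp\{-cr^{3/2}(t/T_l)^{1/4}\}\le CRt^{-2/3}e^{-cr^{3/2}}. \tag{8.5}
$$
The accumulated error is $5\sum_lm_l\le Crt^{1/3}$.

*Step 4: the two remaining time intervals.* For the upper bound, apply Lemma 5.3 at each site in $\mathcal R$ at time $T_*$. Together with (8.4), this gives $z(\cdot,T_*)\le W^+(\cdot,T_*)+CT_*$, outside a further event of probability $CRe^{-T_*}$. Since $T_*\ge t^{1/3}+r^{3/2}$, this probability is absorbed in (8.5). Step 3 then yields
$$z(x_0,t)\le V(x_0,t)+Crt^{1/3}.$$

For the lower bound, start Step 3 from $z(\cdot,0)\ge W^-(\cdot,0)-1$. It yields, for all $i$,
$$z(i,t-T_*)\ge W^-(i,t-T_*)-Crt^{1/3}\ge V(x_0,t)-Crt^{1/3}-C|i-x_0|.$$
The lower version of Lemma 5.3 now gives $z(x_0,t)\ge V(x_0,t)-Crt^{1/3}$, outside an event of probability $Ce^{-T_*}$.

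Finally, $Rt^{-2/3}\le Cs^2t^{2/3}\le C(\varepsilon^2t^{2/3}+r)$. So (8.5) is at most $C(1+\varepsilon^3t)e^{-cr^{3/2}}$, which proves Theorem 4. ∎

## 9. Proof of Theorem 2 and Theorem 3(c)

### Proof of Theorem 2

Write $\varepsilon=\varepsilon_n$ and $A=\|u_0\|_\infty+1$, and normalize $z^n(0,0)=0$. Call a sequence of events *negligible* if its probabilities are $O(e^{-cn\varepsilon^2})$ for some $c>0$. We first show that for each $x$ and $\delta>0$ the events
$$
\big|(n\varepsilon)^{-1}\bar z^n([nx]+[vt_n],t_n)-U(x,t)\big|>\delta \tag{9.1}
$$
are negligible.

Fix $\alpha\in(0,1)$ and put $U_0^\pm(y)=U_0(y)\pm\alpha(1+|y|)$. Let $z^\pm$ start from $[V_0^\pm(i)]$, where
$$V_0^\pm(y)=\rho y+n\varepsilon U_0^\pm(y/n).$$
By (2.1) and (5.3), outside a negligible event we have $z^-\le z^n\le z^+$ initially, and hence at all times.

*Case 1: $H''(\rho)\ne0$.* Assume $H''(\rho)>0$. Apply Theorem 4 to $z^\pm$ with
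$$r=\alpha n\varepsilon\,t_n^{-1/3}=\alpha t^{-1/3}(n\varepsilon^2)^{2/3}.$$
Since $\varepsilon^3t_n=tn\varepsilon^2$, a deviation of $z^\pm$ from $V^\pm$ by more than $\alpha n\varepsilon$ at the point in (9.1) is negligible. As in (8.2),
$$
\frac{\bar V^\pm(nx+vt_n,t_n)}{n\varepsilon}=\min_y\max_{|a|\le A}\big\{U_0^\pm(y)+a(x-y)-t\varepsilon^{-2}B(\rho+\varepsilon a)\big\}.
$$
Here $\varepsilon^{-2}B(\rho+\varepsilon a)\to\frac12H''(\rho)a^2$ uniformly for $|a|\le A$. The limit of the right side is therefore (2.3) with initial value $U_0^\pm$. Its minimizers lie within $AtH''(\rho)$ of $x$, so it differs from $U(x,t)$ by $O(\alpha)$. Taking $\alpha$ small proves the claim.

*Case 2: $H''(\rho)=0$.* By mollification, choose $\Theta$ with bounded first and second derivatives such that
$$U_0(y)+2\alpha(1+|y|)\le\Theta(y)\le U_0(y)+3\alpha(1+|y|).$$
Define $W$ by $\bar W(y,\tau)=n\varepsilon\,\Theta((y-v\tau)/n)$. Apply (7.7) with $s=A\varepsilon$ and $m=j\alpha n\varepsilon$ on the strips $jn\le|i-v\tau|\le(j+1)n$. For a large constant $R$, this shows that outside a negligible event $z^+\le W$ wherever $|i-v\tau|\ge Rn$ and $\tau\le t_n$.

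The slopes $\lambda$ of $W$ satisfy $H'(\lambda)-v=O(\varepsilon^2)$ and $B(\lambda)=O(\varepsilon^3)$. Through any point, draw the line and the plane that correspond to the slope and value of $W$ there. Within distance $w$ of this line, up to time $t_n$,
$$|W-\Pi|\le C\varepsilon(w+\varepsilon^2t_n)^2/n+C\varepsilon^3t_n.$$
Fix $\omega>0$. For large $n$ the line is thus good for $w=\omega n$ and $m=C_\Theta\omega^2n\varepsilon$, where $C_\Theta$ does not depend on $\omega$.

Lemma 8.1 allows slabs of duration $c_2n/(C_\Theta\varepsilon)$. The number of slabs needed to reach $t_n$ is therefore bounded independently of $n$ and $\omega$. Each needs a number of lines bounded in $n$, and $m^2/w$ is a constant multiple of $n\varepsilon^2$. Hence $z^+\le W+C\omega^2n\varepsilon$ up to time $t_n$, outside a negligible event. The lower bound on $z^-$ is symmetric. Taking first $\alpha$ and then $\omega$ small proves the claim in this case too.

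*Test functions.* Couple $\eta^n$ with an equilibrium process $\tilde\eta\le\eta^n$ of density $\rho-A\varepsilon$. The measure
$$\frac1{n\varepsilon}\sum_i(\eta^n-\tilde\eta)([vt_n]+i,t_n)\,\delta_{i/n}$$
is nonnegative. By (9.1) and (5.2), its mass on $(x,y]$ converges to $\int_x^y(u(\cdot,t)+A)$, with negligible deviations. Bounding $\phi$ above and below by step functions extends this to the integral of $\phi$. By (5.2) again,
$$\frac1{n\varepsilon}\sum_i\big(\tilde\eta([vt_n]+i,t_n)-\rho\big)\phi(i/n)\longrightarrow-A\int\phi,$$
also with negligible deviations. Adding the two limits gives (2.4). ∎

### Proof of Theorem 3(c)

The upper bounds follow from parts (a) and (b). For the lower bounds, assume $H''(\rho)>0$. For a large constant $A$, put
$$V_0(y)=\rho y+At^{1/3}\big(2|yt^{-2/3}-1|-1\big).$$
Take $y=t^{2/3}$ in (3.1) and use (8.2). For large $t$ this gives $\bar V([vt],t)\le(C-A)t^{1/3}$, with $C$ independent of $A$.

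Apply Theorem 4 with $\varepsilon=4At^{-1/3}$ and $r=A/2$. Once $A$ is large, the process started from $[V_0]$ satisfies $\bar z([vt],t)\le-t^{1/3}$ with probability at least $1/2$.

Now consider the probability that the equilibrium initial heights lie below $V_0$ everywhere. By Donsker's theorem, with (5.3) for distant sites, it converges to the probability that a two-sided Brownian motion of variance $\chi$ stays below $A(2|x-1|-1)$. This limit is positive, because the barrier is positive at the origin and grows linearly. By monotonicity, in equilibrium and for large $t$,
$$P\{\bar z([vt],t)\le-t^{1/3}\}\ge c.$$
This gives the lower bounds for the height.

By (7.3) and (5.6),
$$\mathrm{Var}(J_0-J_N)=2\chi N-2\chi\hat E\big(N-|Q(t)-[vt]|\big)^+\le2\chi\hat E|Q(t)-[vt]|.$$
As $N\to\infty$, the variables $J_0$ and $J_N$ become independent. Fatou's lemma gives
$$\chi\hat E|Q(t)-[vt]|\ge\mathrm{Var}\,z([vt],t)\ge ct^{2/3}.$$
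Jensen's inequality gives the higher moments. ∎

## 10. The stick process

The stick process has real occupation variables and does not belong to the class of Section 2. For it, Theorem 4 follows from the variational formula.

Take a rate one Poisson process in the plane. Let $\Gamma_y(a,t)$ be the infimum of those $h>0$ for which $(y,y+h]\times(0,t]$ contains an increasing sequence of $a$ points, and write $\Gamma=\Gamma_0$. We use the following two facts from Seppäläinen (2001), equation (4.3) and Lemma 5.2. First,
$$z(k,t)=\inf_{i\le k}\{z(i,0)+\Gamma_{z(i,0)}(k-i,t)\}. \tag{10.1}$$
Second, for $a/t$ in a compact subset of $(0,\infty)$ and $0\le r\le t^{2/3}$,
$$P\{|\Gamma(a,t)-a^2/4t|\ge rt^{1/3}\}\le Ce^{-cr^{3/2}}. \tag{10.2}$$
Since $\Gamma\ge0$, the lower tail bound extends to all $r$.

Let $z(i,0)=V_0(i)$, where $V_0'\in[\lambda_1,\lambda_2]\subset K\subset(0,\infty)$ and $\lambda_2-\lambda_1=\varepsilon$. We may assume that $t$ is large. The function
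$$F(a)=V_0(k-a)+a^2/4t-V(k,t)$$
vanishes somewhere in $[2\lambda_1t,2\lambda_2t]$, and
$$F(a)\ge\mathrm{dist}(a,[2\lambda_1t,2\lambda_2t])^2/4t.$$
The upper tail in (3.2) follows from a single term of (10.1), together with (10.2).

For the lower tail, put $x=V(k,t)-rt^{1/3}$, and apply to the Poisson points the half-turn that sends $(x,t)$ to the origin. If $z(k,t)<x$, then in the rotated picture some integer $a\ge0$ satisfies
$$\Gamma(a,t)\le x-V_0(k-a)=a^2/4t-F(a)-rt^{1/3}. \tag{10.3}$$
The right side is at most $\lambda_2a-\lambda_1^2t$. So (10.3) is impossible for $a\le ct$. For $a\ge Ct$ its probability is at most $(\lambda_2at)^a/(a!)^2\le e^{-a}$.

Divide the remaining values of $a$ into blocks $[a_0,a_0+t^{2/3}]$. We use a standard extension argument, as in Basu, Sidoravicius and Sly (2014). Suppose $\Gamma(a,t)\le a^2/4t-r't^{1/3}$ for some $a$ in a block, and take the first such $a$. Extend the corresponding sequence by $2a_0-a$ points during the time interval $(t,2t]$. By independence and (10.2), with conditional probability at least $1/2$ we get
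$$\Gamma(2a_0,2t)\le a_0^2/2t-(r'-C)t^{1/3}.$$
By (10.2) again, the event for the block has probability at most $Ce^{-c(r')^{3/2}}$. Sum over the blocks, using the quadratic lower bound on $F$. The result is $C(1+\varepsilon t^{1/3})e^{-cr^{3/2}}$, which proves (3.2).

Formula (10.1) is monotone in the initial heights, and the stick process is attractive. Case 1 and the test function argument of Section 9 therefore apply, and prove Theorem 2 for the stick process. ∎
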